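\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\bO}{\mathbb O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\tA}{\widetilde A}
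\newcommand{\hW}{\widehat W}
\newcommand{\sT}{\mathsf T}
\newcommand{\KL}{\unlhd}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\act}{act}

\begin{document}
\title{The primitive spectrum in positive characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\fg$ be the Lie algebra of a reductive group $G$ in large characteristic. We describe the primitive spectrum of $U(\fg)$, up to conjugation by $G$, as a topological space. For a regular integral central character, the $G$-orbits ordered by closure form the poset of left cells of the \emph{affine} Weyl group, and there is a similar description for every central character. This is the modular counterpart of the theorems of Duflo, Joseph and Vogan. It determines which simple modules occur in the degenerations of a given one, a question raised by Humphreys.

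The classification comes with a stronger statement. Expanding the formal character of any module in category $\cO$ in the affine Kazhdan-Lusztig basis yields the radical of the largest invariant ideal which annihilates it. We use this to compute the Jacobson topology across central characters and to recover the poset of characteristic zero by reduction modulo $p$. We also classify the corresponding ideals for $\mathfrak{gl}(m|n)$.
\end{abstract}

\section{Introduction.}

Two theorems govern the primitive ideals of a complex semisimple Lie algebra. By Duflo \cite{Du} they are the annihilators of simple highest weight modules, and by Joseph and Vogan \cite{Jo,Vo} their inclusions are given by the left Kazhdan-Lusztig quasi-order (KL order) of \cite{KL} on the Weyl group. Coulembier and Musson \cite{CM} recast this as a quasi-order $\KL$ on all integral weights, conjectured that its analogue describes the inclusions for $\mathfrak{gl}(m|n)$, and studied the resulting topological space. Their conjecture was proved by Coulembier \cite{Co}. In this paper we show that the same principle holds in positive characteristic, with the affine Weyl group in place of the finite one.

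So let $\fg$ be the Lie algebra of a reductive group $G$ in characteristic $p$. All simple $\fg$-modules are finite dimensional, and there are no proper inclusions between primitive ideals. On the other hand $G$ now moves ideals, and the natural object is the quotient space $\Prim U(\fg)/G$. Its points are the \emph{$G$-primitive} ideals, that is, the intersections of the conjugates of a primitive ideal. In characteristic zero these would just be the primitive ideals. An inclusion between them means that one simple module occurs in a limit of conjugates of another, see Proposition \ref{limit}.

Humphreys \cite{Hu} conjectured that the simple modules in a regular block with nilpotent $p$-character $\chi$, up to the centraliser of $\chi$, correspond to the left cells in the two-sided cell which Lusztig \cite{Lu} attaches to $\chi$. In \S 4.7 of that paper he observed that in low rank the degenerations of simple modules appear to follow the geometry of the cells, and asked for a rigorous theory. For large $p$, the correspondence within one two-sided cell is essentially contained in the work of Bezrukavnikov and Losev \cite{BL2}, and we make no claim to it. Bezrukavnikov \cite{Be1,Be2} identified the order on \emph{two-sided} cells with the closure order on nilpotent orbits. Particular invariant ideals, and reductions of ideals and modules from characteristic zero, are studied in \cite{ATW,BL1,We}. As far as we know, the inclusion order itself has not been determined before.

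The classical arguments are not available here. The simple objects of the modular category $\cO$ are restricted modules, so their annihilators are maximal and account only for the orbit $\chi=0$. Most of the affine Kazhdan-Lusztig combinations $c(\mu)$ of Verma characters are virtual characters, so there is no module $L(\mu)$ whose annihilator could define an ideal.

We prove two results, which together form Theorem \ref{main}. The first is that the $G$-primitive ideals can nevertheless be labelled by weights, in such a way that
$$J(\mu)\subseteq J(\nu)\quad\Leftrightarrow\quad \mu\KL\nu,$$
where $\KL$ is the left KL order of the integral affine Weyl group. Singular and non-integral central characters are included. The second result characterises this labelling. For \emph{every} module $M$ in category $\cO$,
$$\ch M=\sum_\mu n_\mu c(\mu)\quad\Rightarrow\quad \operatorname{rad}\Big(\bigcap_{g\in G}g(\ann M)\Big)=\bigcap_{n_\mu\ne0}J(\mu).$$
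Thus a formal character determines, up to conjugacy, all simple subquotients of $M$ as a $\fg$-module, including the non-restricted ones.

Characters are constant in flat families, so the second result also controls limits in which the central character moves. In Section \ref{sectop} we use it to determine the closure of an arbitrary subset of $\Prim U(\fg)/G$. In Section \ref{secapp} we show that reduction modulo $p$ embeds the poset of Joseph and Vogan into ours, and give an application to $\mathfrak{gl}(m|n)$.

The proof occupies Sections \ref{sectrans} to \ref{secprin}. It relies on the localisation theorem of \cite{BMR}, the noncommutative Springer resolution of \cite{BM} and Bezrukavnikov's equivalence \cite{Be2}. The use of perverse bimodules follows \cite{Be2,BL2}, and the coherent description of category $\cO$ is due to Losev \cite{Lo}. The new steps are to measure the support of a bimodule in the spectrum of the noncommutative resolution, rather than in the nilpotent cone, to identify this support with the left order, and to show that it can be read off from characters. Our lower bound on $p$ depends only on the root datum, but it is not explicit.

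\section{Preliminaries.}\label{secprel}

We fix an algebraically closed field $k$ of characteristic $p$ and a connected reductive group $G$ over $k$ with simply connected derived group. We always assume that $p$ is \emph{large}, meaning that it exceeds a bound depending only on the root datum. This bound is greater than the Coxeter number, and is chosen so that the arguments of Subsection \ref{ssred} apply to the derived groups of all Levi subgroups.

Fix a maximal torus and a Borel subgroup $T\subset B$. We write $X$ for the character lattice, $R$ for the roots, $R^+$ for the roots of $B$, $\rho$ for their half sum, and $W$ for the Weyl group, with longest element $w_0$. Lie algebras are denoted by gothic letters. The algebra $U=U(\fg)$ is free of finite rank over its $p$-centre $k[\fg^{*(1)}]$. We will usually omit the Frobenius twist from the notation. Central characters are characters of $U^G$.

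\subsection{Supports.}

Let $\Lambda$ be an algebra over an algebraically closed field, finite over an affine central subalgebra $Z$, and let $G$ act rationally on $\Lambda$ preserving $Z$. We identify $\Prim\Lambda$ with the set of simple modules. Its closed sets are the $V(I)=\{L\,|\,IL=0\}$. For an ideal $I$ and a finitely generated module $M$ we set
$$I^\flat=\bigcap_{g\in G}gI,\qquad \Supp M=V((\ann M)^\flat).$$
The support of an extension is the union of the supports. The support of a complex is that of its cohomology.

Suppose that $L\in\Prim\Lambda$ lies over $e\in\Spec Z$, and let $\widehat Z$ be the completion at $e$. There is a primitive idempotent $\varepsilon_L\in\Lambda\otimes_Z\widehat Z$ which kills all simple modules over $e$ except $L$. By Nakayama's lemma the following are equivalent: $L\in V(\ann M)$; $\varepsilon_L(M\otimes_Z\widehat Z)\neq0$; $L$ is a subquotient of $M$; $L$ is a composition factor of the fibre $M_e$.

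In all our examples $\Spec Z$ is a subvariety of $\fg^*$ or of its Frobenius twist. The stabilisers $G_e$ are then smooth, apart from a Frobenius kernel which preserves all ideals. Let $\Gamma$ be the $G$-orbit of $L$ and $\bO$ that of $e$. We call $I_\Gamma=(\ann L)^\flat$ a \emph{$G$-primitive ideal}. Taking the fibre at $e$ identifies equivariant $\Lambda|_{\bO}$-modules with $G_e$-equivariant $\Lambda_e$-modules. Hence $(\Lambda/I_\Gamma)_e$ is the semisimple quotient of $\Lambda_e$ whose simple modules are the $G_e$-conjugates of $L$. It follows that $\Gamma$ is the part of $\overline\Gamma=V(I_\Gamma)$ lying over $\bO$. In particular, orbits are locally closed and correspond bijectively to $G$-primitive ideals. Moreover $\Lambda/I_\Gamma$ is torsion-free over the coordinate ring of $\overline\bO$, since an element which kills $gL$ for a dense set of $g$ does so for all $g$.

\begin{lemma}\label{sat}
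If $I$ is a $B$-stable ideal of $\Lambda$, then $V(I^\flat)=G\cdot V(I)$.
\end{lemma}
\begin{proof}
The algebras $\Lambda/gI$, for $gB\in G/B$, form a coherent sheaf $\cF$ on $G/B\times\Spec Z$, and $\Lambda/I^\flat$ embeds in its global sections. Let $L\in V(I^\flat)$. By flat base change, $\varepsilon_L(\cF\otimes_Z\widehat Z)\ne0$. As $G/B$ is proper, the support of this sheaf meets the closed fibre. So $L$ is a composition factor of $(\Lambda/gI)_e$ for some $g$. The other inclusion is clear.
\end{proof}

\subsection{Category $\cO$.}

Let $h_\alpha\in\ft$ be the coroot of $\alpha$. We call $\zeta\in\ft^*$ \emph{adapted} if each $\zeta(h_\alpha)$ is either zero or not in $\F_p$, and we then set $R_\zeta=\{\alpha\,|\,\zeta(h_\alpha)=0\}$. For any $\xi\in\ft^*$, the roots with $\xi(h_\alpha)\in\F_p$ form a Levi subsystem. So $\xi=\zeta+d\mu$ with $\zeta$ adapted and $\mu\in X$.

For adapted $\zeta$, let $\cO_\zeta$ be the category of finitely generated $U$-modules with a compatible rational action of $B$, whose differential is $x\mapsto x-\zeta(x)$. It contains the Verma modules $M_\zeta(\mu)$ with highest $T$-weight $\mu\in X$. We write $[\mu]=\ch M_\zeta(\mu)$ for the formal $T$-character, and we drop the index $\zeta$ when $\zeta=0$. By Lemma \ref{sat}, the support of $M\in\cO_\zeta$ consists of the conjugates of the simple subquotients of $M$ as a $U$-module.

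Every object of $\cO_\zeta$ is a quotient of a module with a Verma flag. An object which is projective over $U(\mathfrak n^-)$ is graded free, so has a Verma flag. Since $U(\mathfrak n^-)$ has finite global dimension, $\ch$ identifies the Grothendieck group of $\cO_\zeta$ with $\bigoplus_{\mu\in X}\Z[\mu]$. For a closed $G$-stable set $Y\subseteq\Prim U$, let $K_Y$ be the span of the characters of the modules with support in $Y$. It is already spanned by the modules annihilated by the ideal of $Y$.

\subsection{Localisation.}

Suppose that $G$ is semisimple. Let $\cN\subset\fg^*$ be the nilpotent cone and $\pi:\tN=G\times^B\fb^\perp\to\cN$ the Springer resolution. We write $\cL(\mu)$ for the equivariant line bundle on $G/B$ with fibre $k_\mu$ at the base point, and also for the corresponding bundle on $\tN$. Let $\cD_\mu$ be the sheaf of crystalline differential operators on $\cL(\mu+2\rho)$. With this normalisation, the delta module $\delta_\mu$ at the base point has global sections $M(\mu)$, and $\cL(\nu-\mu)\otimes\delta_\mu=\delta_\nu$. Let $U_\mu$ be the quotient of $U$ by the central character of $M(\mu)$. The following combines Theorem 3.2, Propositions 3.4.1 and 5.2.1 and Lemma 6.1.2 of \cite{BMR}.

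\begin{theorem}\label{BMR}
\begin{itemize}
\item[\rm(i)] We have $R\Gamma(\cD_\mu)=U_\mu$. If $\mu$ lies inside an alcove, $R\Gamma$ is an equivalence between the bounded derived categories of coherent $\cD_\mu$-modules and finitely generated $U_\mu$-modules.
\item[\rm(ii)] If $\lambda$ lies in the closure of the alcove containing $\mu$, the translation functor $\sT$ from $\mu$ to $\lambda$ satisfies $\sT\circ R\Gamma\cong R\Gamma\circ(\cL(\lambda-\mu)\otimes-)$.
\item[\rm(iii)] The algebra $U_{-\rho}$ is Azumaya over $\cN$, and $\cD_{-\rho}=\pi^*U_{-\rho}$.
\end{itemize}
\end{theorem}

\section{The affine left Kazhdan-Lusztig order.}

\subsection{The description of the primitive spectrum.}

Fix an adapted $\zeta$, and let $W_\zeta$ be the Weyl group of $R_\zeta$. The group $\hW=W_\zeta\ltimes X$ acts on $X$ by
$$wt_\eta\cdot\mu=w(\mu+p\eta+\rho)-\rho,$$
and on characters by $x[\mu]=[x\cdot\mu]$. Two Verma modules in $\cO_\zeta$ have the same central character if and only if their highest weights lie in one $\hW$-orbit. The corresponding summands of $\cO_\zeta$ will be called blocks.

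The subgroup $W_a=W_\zeta\ltimes\Z R_\zeta$ is a Coxeter group, generated by the set $S$ of reflections in the walls of the alcove
$$\mathsf C=\{\mu\,|\,-p<\langle\mu+\rho,\alpha^\vee\rangle<0\ \mbox{ for all }\alpha\in R_\zeta\cap R^+\}.$$
We have $\hW=\Omega\ltimes W_a$, where $\Omega$ is the stabiliser of $\mathsf C$, or equivalently the normaliser of $S$. The Kazhdan-Lusztig basis of $\Z\hW$ is
$$C_{\omega x}=\sum_{y\le x}(-1)^{\ell(x)-\ell(y)}P_{y,x}(1)\,\omega y\qquad(\omega\in\Omega,\ x\in W_a).$$
We extend the left KL order $\le_L$ to $\hW$ by declaring that $\omega x\le_L\omega'y$ when $x\le_Ly$. Our convention is that of \cite{KL}, so $x\le_Ly$ and $ys<y$ imply $xs<x$. If $xs<x$, then $C_xs=-C_x$. A subset of the basis spans a left ideal if and only if it is closed under going down in $\le_L$.

Each weight can be written as $x\cdot\lambda$, with $\lambda\in\overline{\mathsf C}$ and with $xs>x$ for all $s\in S$ which fix $\lambda$. We call such an expression \emph{reduced}.

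\begin{definition}
For reduced expressions we set $c(x\cdot\lambda)=C_x[\lambda]$, and
$$x\cdot\lambda\KL y\cdot\lambda\quad\Leftrightarrow\quad y\le_Lx.$$
Weights in different $\hW$-orbits are unrelated.
\end{definition}

Both notions are independent of the choice of $\lambda$ in its $\Omega$-orbit, and the $c(\mu)$ form a basis of the Grothendieck group of $\cO_\zeta$. The quasi-order $\KL$ is the affine version of the one in Section 5.1 of \cite{CM}.

\begin{theorem}\label{main}
Let $p$ be large and $\zeta$ adapted. There is a unique family of $G$-primitive ideals $J_\zeta(\mu)$ of $U$, indexed by $\mu\in X$, with the following properties.
\begin{itemize}
\item[\rm(i)] Every $G$-primitive ideal with the central character of $M_\zeta(\mu)$ equals $J_\zeta(\nu)$ for some $\nu\in\hW\cdot\mu$.
\item[\rm(ii)] $J_\zeta(\mu)\subseteq J_\zeta(\nu)\quad\Leftrightarrow\quad\mu\KL\nu$.
\item[\rm(iii)] If $M\in\cO_\zeta$ and $\ch M=\sum_\mu n_\mu c(\mu)$, then $\Supp M=\bigcup_{n_\mu\neq0}V(J_\zeta(\mu))$.
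\item[\rm(iv)] The characters of the modules in $\cO_\zeta$ annihilated by $J_\zeta(\mu)$ span $\bigoplus_{\mu\KL\nu}\Z\, c(\nu)$.
\end{itemize}
\end{theorem}

Every central character occurs in (i) for some $\zeta$. For $\lambda\in\overline{\mathsf C}$, the $G$-orbits of simple modules with the central character of $M_\zeta(\lambda)$ are therefore indexed by the left cells of $W_a$ whose right descent set contains no reflection fixing $\lambda$. The closure order on these orbits is $\le_L$. The theorem also contains an analogue of Duflo's theorem.

\begin{corollary}\label{duflo}
Every $G$-primitive ideal equals $(\ann M)^\flat$ for a quotient $M$ of a Verma module.
\end{corollary}
\begin{proof}
By (iv), some module annihilated by $J_\zeta(\mu)$ has $n_\mu\ne0$. It has a finite filtration by quotients of Verma modules, and one of these, say $M$, has $n_\mu\neq0$. By (iii) we have $(\ann M)^\flat\subseteq J_\zeta(\mu)$, so equality holds.
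\end{proof}

Applying (ii) and (iii) for a second family to this module $M$ proves the uniqueness in Theorem \ref{main}. Existence can be proved one block at a time.

\subsection{A characterisation of the simple reflections.}

The proof will compare two copies of $\Z\hW$, one coming from perverse sheaves and one from Verma modules. The next lemma ensures that their Coxeter generators match, whichever normalisations are used.

\begin{lemma}\label{pin}
Let $r\in\hW$ have order two and let $\delta=\pm1$. If the left ideal $\mathcal I=\{f\in\Z\hW\,|\,fr=\delta f\}$ is spanned by elements of the Kazhdan-Lusztig basis, then $r\in S$ and $\delta=-1$.
\end{lemma}
\begin{proof}
The ideal $\mathcal I$ is non-zero and is generated by elements $C_x$ with $x\in W_a$. Consider one of these. Its support is $\Sigma=\{y\,|\,y\le x\}$, so $\Sigma r=\Sigma$. In particular $r\in W_a$. Choose a simple affine root $\alpha$ with $r\alpha<0$, and let $s\in S$ be its reflection.

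For an affine root $\beta$, let $n(\beta)$ be the number of $y\in\Sigma$ with $y\beta<0$. If $\beta>0$, right multiplication by $s_\beta$ injects these elements into their complement in $\Sigma$. Hence $n(\beta)\le|\Sigma|/2\le n(-\beta)$, with equality only if $\Sigma s_\beta=\Sigma$. From $\Sigma r=\Sigma$ we get $n(\alpha)=n(r\alpha)\geq|\Sigma|/2$. Thus $\Sigma s=\Sigma$, so $xs<x$ and $C_xs=-C_x$.

Since $s$ does not depend on $x$, we have $fs=-f$ for all $f\in\mathcal I$. Taking $f=1+\delta r$ and comparing coefficients of the identity gives $r=s$ and $\delta=-1$.
\end{proof}

\section{A translation principle for invariant ideals.}\label{sectrans}

Here we reduce Theorem \ref{main} to the \emph{principal block}, meaning that $G$ is semisimple, $\zeta=0$, and the weights lie in the orbit of $\lambda_0=-2\rho\in\mathsf C$.

\subsection{Translation to the walls.}

Let $G$ be semisimple and let $\sT$ be as in Theorem \ref{BMR}(ii). This functor is exact, preserves $\cO$ and commutes with twisting by $G$. By the usual computation with weights, see \cite[II.7]{Ja2}, it sends $[x\cdot\mu]$ to $[x\cdot\lambda]$.

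\begin{lemma}\label{wall}
The set $\mathcal V=\{L\in\Prim U_\mu\,|\,\sT L\neq0\}$ is open, and $\sT$ induces an equivariant homeomorphism $\mathcal V\to\Prim U_\lambda$. Under it, $\Supp\sT M$ corresponds to $\mathcal V\cap\Supp M$ for any $U_\mu$-module $M\in\cO$. Every $U_\lambda$-module in $\cO$ has the form $\sT M$.
\end{lemma}
\begin{proof}
By Theorem \ref{BMR} we have $\sT\cong R\Hom(P,-)$, with $P=R\Gamma(\cL(\mu-\lambda)\otimes\cD_\lambda)$. As $\sT$ is exact, $P$ is a finitely generated projective $U_\mu$-module, and $\End(P)^{\rm op}=\sT P=U_\lambda$. Up to Morita equivalence, $\sT$ is therefore truncation by an idempotent. This gives the first two claims. It also shows that $\sT\sT'\cong{\rm id}$, where $\sT'$ is the left adjoint. Now $\sT'$ is translation out of the wall followed by $U_\mu\otimes_U-$, so it preserves $\cO$.
\end{proof}

\begin{proposition}\label{red1}
If Theorem \ref{main} holds for the principal block of the derived group of $G$, it holds for $G$ and $\zeta=0$.
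\end{proposition}
\begin{proof}
Suppose first that $G$ is semisimple, and apply Lemma \ref{wall} with $\mu=\lambda_0$ and $\lambda\in\overline{\mathsf C}$. Then $\sT$ sends $c(x\cdot\lambda_0)$ to $c(x\cdot\lambda)$ if the expression $x\cdot\lambda$ is reduced, and to zero otherwise.

Let $\Gamma$ be the orbit with ideal $J(x\cdot\lambda_0)$. Choose $M$ annihilated by this ideal such that $c(x\cdot\lambda_0)$ occurs in $\ch M$. Then $\Supp M=\overline\Gamma$. As $\mathcal V$ is open, $\Gamma\subseteq\mathcal V$ if and only if $\sT M\ne0$. If $x\cdot\lambda$ is reduced then $\ch\sT M\ne0$. If it is not, then neither is $y\cdot\lambda$ for any $y\le_Lx$, so $\ch\sT M=0$.

For reduced $x\cdot\lambda$ we may therefore define $J(x\cdot\lambda)$ as the ideal of $\sT\Gamma$. Properties (i)--(iv) now follow from Lemma \ref{wall}. Note that in (iii) we can first pass to the subquotients of a filtration, so as to assume that the module is a $U_\lambda$-module.

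In general $\fg=\fg'\oplus\mathfrak z$, with $\fg'$ the derived algebra and $\mathfrak z$ the centre. The category $\cO$ decomposes according to the cosets of $\Z R$ in $X$. On each summand $\mathfrak z$ acts by scalars, and restriction to $\fg'$ is an equivalence with the corresponding summand for $\fg'$, preserving the $c(\mu)$. We let $J(\mu)$ be generated by the corresponding ideal of $U(\fg')$ and the kernel of $d\mu$ in $U(\mathfrak z)$.
\end{proof}

\subsection{Non-integral central characters.}

Let $G_\zeta\supseteq T$ be the Levi subgroup with roots $R_\zeta$, and put $B_\zeta=B\cap G_\zeta$.

\begin{proposition}\label{red2}
If Theorem \ref{main} holds for $G_\zeta$ and $0$, it holds for $G$ and $\zeta$.
\end{proposition}
\begin{proof}
Let $\sigma$ be the semisimple $p$-character determined by $\zeta$. Its centraliser is $G_\zeta$. Put $\Xi=\sigma+\cN_\zeta$, where $\cN_\zeta$ is the nilpotent cone of $\fg_\zeta^*$. The simple modules with the central character of some $M_\zeta(\mu)$ are those with $p$-character in the closed set $G\cdot\Xi\cong G\times^{G_\zeta}\Xi$. Hence their $G$-stable closed subsets correspond to the $G_\zeta$-stable closed subsets of $\Prim U|_\Xi$.

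Choose a parabolic subalgebra $\fp$ with Levi factor $\fg_\zeta$, and let $R'$ be the set of roots of its nilradical. By the theorem of Kac-Weisfeiler and Friedlander-Parshall, see \cite{FP} or \cite[\S7]{Ja1}, induction from $\fp$ identifies $U_\chi(\fg)$ with a matrix algebra over $U_\chi(\fg_\zeta)$ for every $\chi\in\Xi$. The action of $U|_\Xi$ on the module induced from $U(\fg_\zeta)|_\Xi$ thus gives a map between vector bundles on $\Xi$ which is an isomorphism on each fibre. So induction is a $G_\zeta$-equivariant Morita equivalence between $U(\fg_\zeta)|_\Xi$ and $U|_\Xi$. Twisting by the character $-\zeta$ of $\fg_\zeta$ replaces $\Xi$ by $\cN_\zeta$.

A module $M\in\cO_\zeta$ is a $B$-equivariant sheaf on
$$\sigma+\fb^\perp\ \cong\ B\times^{B_\zeta}\big(\sigma+(\fb^\perp\cap\fg_\zeta^*)\big).$$
Let $\overline M$ be its restriction to the slice $\sigma+(\fb^\perp\cap\fg_\zeta^*)$, and let $M'$ be the $\fg_\zeta$-module which corresponds to $\overline M$ as above. Then $M\mapsto M'$ is an equivalence from $\cO_\zeta$ to the category $\cO$ of $\fg_\zeta$, and it matches supports.

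It remains to compare characters. The Koszul resolution of the slice, and the description of $\overline M$ as an induced module, give
$$\ch M\prod_{\alpha\in R^+\setminus R_\zeta}(1-e^{-p\alpha})=\ch\overline M=\ch M'\prod_{\alpha\in R'}\frac{1-e^{-p\alpha}}{1-e^{-\alpha}}.$$
Let $\gamma$ be the sum of the roots in $R^+\cap(-R')$. It follows that $M\mapsto M'\otimes k_{p\gamma}$ sends $[\mu]$ to the character of the Verma module for $\fg_\zeta$ with highest weight $\mu+\gamma$. On the coroots of $R_\zeta$, the weight $\rho-\gamma$ agrees with the half sum of $R^+\cap R_\zeta$. Hence $\mu\mapsto\mu+\gamma$ intertwines the two actions of $\hW$, and so also the bases $c(\mu)$ and the quasi-orders $\KL$.
\end{proof}

\section{The spectrum of the noncommutative Springer resolution.}\label{secspr}

In this section $G$ is semisimple and simply connected over an algebraically closed field $\F$, whose characteristic is zero or large, and $\hW=W\ltimes X$.

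\subsection{Bimodules and their Grothendieck group.}

Bezrukavnikov and Mirkovi\'c \cite[Theorem 1.5.1]{BM} constructed a $G\times\mathbb G_m$-equivariant tilting generator on the Grothendieck resolution $\widetilde\fg$, defined over a finite localisation of $\Z$. As in \cite{Lo} we use its dual, and we denote the restriction of this dual to $\tN$ by $\cT$. Let $\tA$ and $A$ be the \emph{opposites} of the endomorphism algebras on $\widetilde\fg$ and $\tN$ respectively. Then $A$ is a quotient of $\tA$, is finite over $\F[\cN]$, and has finite global dimension. In particular $G$ has finitely many orbits on $\Prim A$. The functor $R\Hom(\cT,-)$ is a derived equivalence from coherent sheaves on $\tN$ to finitely generated $A$-modules. We use it to identify the Grothendieck group of equivariant $A$-modules with $K^G(\tN)=\Z[X]$, where $e^\nu$ is the class of $\cL(\nu)$.

Let $\cB$ be the category of finitely generated $G$-equivariant modules over
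$$A^\sharp=A\otimes_{\F[\fg^*]}\tA^{\rm op},$$
and let $\cK$ be its Grothendieck group. By the support of $N\in\cB$ we always mean its support in $\Prim A$ as a \emph{left} $A$-module. The kernel of $A^\sharp\to A\otimes_{\F[\cN]}A^{\rm op}$ is nilpotent, so $\cK$ is also the Grothendieck group of equivariant $A$-bimodules over $\F[\cN]$. The functors $N\otimes^L_A-$ therefore define an additive map
$$\act:\cK\to\End_\Z(\Z[X]).$$
For $x=wt_\eta\in\hW$, let $m_x$ be the operator $e^\nu\mapsto e^{\eta+w^{-1}\nu}$. These operators are linearly independent, and $m_{xy}=m_ym_x$.

For a closed $G$-stable $Y\subseteq\Prim A$, let $\cB_Y\subseteq\cB$ be the Serre subcategory of objects with support in $Y$, and let $\cK_Y\subseteq\cK$ be the span of their classes. For an orbit $\Gamma$ lying over the orbit of $e\in\cN$, let $\cK(\Gamma)$ be the Grothendieck group of finite dimensional $G_e$-equivariant $A^\sharp_e$-modules annihilated by $I_\Gamma$.

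\begin{lemma}\label{groth}
\begin{itemize}
\item[\rm(i)] If the orbit $\Gamma$ is open in $Y$, then $\cK_Y/\cK_{Y\setminus\Gamma}\cong\cK(\Gamma)$. On objects annihilated by $I_\Gamma$, the isomorphism is given by the fibre at $e$.
\item[\rm(ii)] We have $\cK_Y\cap\cK_{Y'}=\cK_{Y\cap Y'}$.
\item[\rm(iii)] If $N\in\cB$ has class in $\cK_Y$, then $\Supp N\subseteq Y$.
\end{itemize}
\end{lemma}
\begin{proof}
Each object of $\cB_Y$ has a finite filtration whose subquotients are annihilated by ideals $I_{\Gamma'}$ with $\Gamma'\subseteq Y$. Hence $\cB_Y/\cB_{Y\setminus\Gamma}$ is a category of finite length with Grothendieck group $\cK(\Gamma)$, and its simple objects have endomorphism ring $\F$. By d\'evissage, its group $K_1$ is generated by scalar automorphisms of objects. These lift to $\cB_Y$, so the boundary map in the localisation sequence of \cite[\S5]{Qu} vanishes. Thus
$$0\to K_0(\cB_{Y\setminus\Gamma})\to K_0(\cB_Y)\to\cK(\Gamma)\to0$$
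is exact. By induction each $K_0(\cB_Y)$ embeds in $\cK$, and (i) follows.

For every $\Gamma$, lift the simple classes in $\cK(\Gamma)$ to objects annihilated by $I_\Gamma$. This gives a basis of $\cK$ in which $\cK_Y$ is spanned by the elements belonging to the orbits in $Y$, proving (ii).

For (iii), put $Y'=\Supp N$. If $Y'\not\subseteq Y$, some orbit $\Gamma$ open in $Y'$ is not in $Y$. By (ii) the class of $N$ lies in $\cK_{Y'\setminus\Gamma}$. But $N$ is a non-zero object of the finite length category $\cB_{Y'}/\cB_{Y'\setminus\Gamma}$, so its class in $\cK(\Gamma)$ is non-zero. This is a contradiction.
\end{proof}

\subsection{The closure order in characteristic zero.}

Let $\F=\overline{\mathbb Q}_\ell$. For any finite equivariant $\F[\cN]$-algebra, the bounded derived category of finitely generated equivariant modules has a perverse $t$-structure of middle perversity, see \cite{AB} and \cite[\S11]{Be2}. Its heart has finite length. The simple objects are the minimal extensions $\IC(\bO,E)$, where $\bO=Ge$ is a nilpotent orbit and $E$ is a simple $G_e$-equivariant module over the fibre at $e$. Being perverse and being a minimal extension are conditions on the underlying complex of coherent sheaves on $\cN$. By a \emph{constituent} of a complex we mean a composition factor of its perverse cohomology.

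Let $D$ be the derived category of sheaves on the affine flag variety of the Langlands dual group, equivariant for the pro-unipotent radical of an Iwahori subgroup. It contains the standard and simple perverse sheaves $\Delta_x$ and $\IC_x$, for $x\in\hW$. If the class of $\Delta_x$ is identified with $x$, then that of $\IC_x$ is $C_x$. The unipotently monodromic Hecke category acts on $D$ by left convolution. By the decomposition theorem, $x\le_Ly$ if and only if $\IC_x$ is a constituent of $\cG*\IC_y$ for some $\cG$ in that category.

We need the following form of Theorems 1 and 54 of \cite{Be2}, see also \cite[\S5]{BL2}. Because we use opposite algebras, left and right are interchanged on the side of bimodules.

\begin{theorem}[Bezrukavnikov]\label{bez}
There is an equivalence $\Phi:D\to D^b(\cB)$ with the following properties.
\begin{itemize}
\item[\rm(i)] It is exact for the perverse $t$-structures.
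\item[\rm(ii)] The functors $\cG*-$ correspond to the functors $-\otimes^L_{\tA}N'$, where $N'$ runs over the bounded complexes of finitely generated equivariant $\tA\otimes_{\F[\fg^*]}\tA^{\rm op}$-modules which are set-theoretically supported over $\cN$.
\item[\rm(iii)] There are an automorphism $\vartheta$ of $\hW$ and a homomorphism $\epsilon:\hW\to\{\pm1\}$ such that $\act(\Phi\Delta_x)=\epsilon(x)m_{\vartheta(x)}$.
\end{itemize}
\end{theorem}

Part (iii) expresses that $\Phi$ lifts the isomorphism of Kazhdan-Lusztig and Ginzburg, under which, at $q=1$, the $\hW$-module $\Z[X]$ is induced from a character of $W$, see \cite[Chapter 7]{CG}. We have absorbed all normalisations into $\vartheta$ and $\epsilon$.

Write $N_x=\Phi(\IC_x)=\IC(\bO,E)$. Since $E$ is simple, it is semisimple as a left $A_e$-module, and its simple summands are conjugate under $G_e$. They determine an orbit $\Gamma_x\subseteq\Prim A$.

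\begin{theorem}\label{char0}
Every $G$-orbit in $\Prim A$ is of the form $\Gamma_x$, and
$$\Gamma_x\subseteq\overline{\Gamma_y}\quad\Leftrightarrow\quad x\le_Ly.$$
The group $\cK_Y$ is spanned by the classes of the $N_x$ with $\Gamma_x\subseteq Y$.
\end{theorem}

We first determine the supports of the simple objects.

\begin{lemma}\label{suppIC}
We have $\Supp N_x=\overline{\Gamma_x}$. If a complex in $D^b(\cB)$ has support in $Y$, then so do its constituents.
\end{lemma}
\begin{proof}
Let $I$ be a $G$-stable ideal of $A$. Restriction along $A^\sharp\to A^\sharp/IA^\sharp$ does not change the underlying complex on $\cN$. It is therefore exact for the perverse $t$-structures and preserves minimal extensions.

For $I=I_{\Gamma_x}$, this shows that $N_x$ comes from $A^\sharp/IA^\sharp$, so its cohomology is annihilated by $I_{\Gamma_x}$. As its restriction to $\bO$ is a shift of the module with fibre $E$, the first claim follows. Now let $I$ be the ideal of $Y$. The same observation shows that all constituents of an object of $\cB$ annihilated by $I$ have support in $Y$. Any complex with support in $Y$ is an iterated extension of shifts of such objects.
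\end{proof}

\begin{proof}[Proof of Theorem \ref{char0}]
Each simple $A_e$-module occurs in a simple equivariant subquotient of the bimodule $A_e$, so every orbit is some $\Gamma_x$. The description of $\cK_Y$ follows from Lemma \ref{suppIC}. Tensoring on the right cannot enlarge the support of a complex of left $A$-modules. By Theorem \ref{bez}(ii) and Lemma \ref{suppIC}, $x\le_Ly$ therefore implies $\Gamma_x\subseteq\overline{\Gamma_y}$.

Conversely, suppose that $\Gamma_x\subseteq\overline{\Gamma_y}$, and write $N_x=\IC(\bO,E)$ with $\bO=Ge$. We will construct $N'$ such that $N_x$ is a constituent of $N_y\otimes^L_{\tA}N'$.

By Lemma \ref{suppIC} there is a largest integer $q$ such that the support of $H=H^q(N_y)$ contains $\Gamma_x$. The fibre $H_e$ then has a simple equivariant left $A_e$-subquotient $H'$ whose simple summands lie in $\Gamma_x$. Put $E'=\Hom_{A_e}(H',E)$. This is an equivariant right $\tA_e$-module, and the evaluation map $H'\otimes_\F E'\to E$ is non-zero, hence onto. Extend the equivariant bimodule $\tA_e\otimes_\F E'$ from $\bO$ to a finitely generated equivariant $\tA$-bimodule $N'$ over $\overline\bO$. The fibre of $H\otimes_{\tA}N'$ at $e$ is $H_e\otimes_\F E'$, and this has $E$ as a composition factor.

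Put $N=N_y\otimes^L_{\tA}N'$. The truncation triangle $\tau_{\le q}N_y\to N_y\to\tau_{>q}N_y$ gives a map
$$H\otimes_{\tA}N'=H^q\big(\tau_{\le q}N_y\otimes^L_{\tA}N'\big)\longrightarrow H^q(N).$$
Its kernel has support in $\Supp\tau_{>q}N_y$, which does not contain $\Gamma_x$. So $E$ is a composition factor of $H^q(N)$ along $\bO$. As a complex on $\cN$, $N$ is supported on $\overline\bO$. After removing the boundary of $\bO$, the perverse $t$-structure on such complexes is a shift of the standard one. Hence $\IC(\bO,E)$ is a constituent of $N$, and $x\le_Ly$.
\end{proof}

\section{The principal block.}\label{secprin}

We return to the field $k$, with $G$ semisimple and $\zeta=0$. The objects of Section \ref{secspr} are now placed on the Frobenius twists of $\cN$ and $\tN$, so that $G$ acts on them through its Frobenius quotient. We regard $0=w_0\cdot\lambda_0$ as the base point of the block until the end of the proof.

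\subsection{From category $\cO$ to bimodules.}

Over the completion of $\cN$ at $0$ the Azumaya algebra $U_{-\rho}$ splits. By Theorem \ref{BMR}(iii), twisting with a line bundle on $G/B$ gives a splitting bundle $\mathcal S_\mu$ for each $\cD_\mu$ over this completion. By \cite{BM}, in the form of \cite[Lemma 4.7]{BL2} and \cite[\S2.2]{Lo}, the bundles $\mathcal S_{-2\rho}$ and $\cT$ have the same indecomposable summands there. Transposition identifies $\cD_{-2\rho}^{\rm op}$ with $\cD_0$ and $\cD_{-\rho}^{\rm op}$ with $\cD_{-\rho}$. It acts on $\tN$ by $-1$, which preserves $\cT$. Hence $\mathcal S_0$ has the same indecomposable summands as $\cT^*$.

Consider the equivariant complex of $(U_0,\,A\otimes_{k[\cN]}U_{-\rho})$-bimodules
$$Q=R\Gamma\big((\cL(\rho)\otimes_{\cO_{G/B}}\cD_{-\rho})\otimes_{\cO_{\tN}}\cT\big).$$
By the previous paragraph, its completion at $0$ lies in degree zero and defines a Morita equivalence. The subset of $\cN$ where either property fails is closed and $G$-stable. It does not contain $0$, so it is empty. Thus $Q$ is a Morita equivalence. Since $U_{-\rho}$ is Azumaya, we obtain an equivariant bijection between the ideals of $U_0$ and those of $A$, which we use to identify
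$$\Prim U_0=\Prim A.$$
For any coherent $\cD_{-\rho}$-module $\cG$, the natural map
\begin{equation}\label{Qloc}
Q\otimes_{A\otimes U_{-\rho}}R\Hom(\cT,\cG)\longrightarrow R\Gamma(\cL(\rho)\otimes_{\cO_{G/B}}\cG)
\end{equation}
is an isomorphism, since it is one for the generator $\cD_{-\rho}\otimes\cT$.

The Verma module $M(-\rho)$ is free of rank $p^{|R^+|}$ over $k[\fb^\perp]$, so it splits $U_{-\rho}$ over $\fb^\perp$. For a $U_0$-module $M\in\cO$ we put
$$F(M)=\Hom_U\big(Q\otimes_{U_{-\rho}}M(-\rho),\,M\big).$$
This is a $B$-equivariant $A|_{\fb^\perp}$-module. The condition on the differential in the definition of $\cO$ says precisely that the Frobenius kernel of $B$ acts trivially on it. We regard it as an equivariant sheaf on $\tN=G\times^B\fb^\perp$. Then $F$ is an equivalence from the $U_0$-modules in $\cO$ to the equivariant coherent $\pi^*A$-modules; this is a version of \cite[Theorem 1.7]{Lo}. By construction, the annihilator in $A$ of the sheaf $F(M)$ corresponds to $(\ann M)^\flat$, and
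\begin{equation}\label{Fprop}
F(M\otimes k_{p\nu})=F(M)\otimes\cL(\nu),\qquad F(M(0))=\cT^*.
\end{equation}
The second formula is \eqref{Qloc} for $\cG=\delta_{-\rho}$. Let $\kappa(M)\in\cK$ be the class of $R\Gamma(F(M)\otimes\cT)$.

\begin{proposition}\label{kappa}
The map $\kappa$ is an isomorphism from the Grothendieck group of the principal block to $\cK$, and $\kappa(K_Y)=\cK_Y$. If $M$ lies in the principal block and $\ch M\in K_Y$, then $\Supp M\subseteq Y$.
\end{proposition}
\begin{proof}
Passing to the sum of the subquotients of a filtration changes neither characters nor supports, so we only need to consider $U_0$-modules. As $\cT^*$ is a tilting generator, the functors $R\Gamma(-\otimes\cT)$ and $-\otimes^L_A\cT^*$ are inverse derived equivalences between equivariant quasi-coherent $A\otimes_k\cO_{\tN}$-modules and equivariant $A\otimes_kA^{\rm op}$-modules. Both have finite cohomological dimension. Their cohomology functors preserve coherence, $k[\cN]$-linearity of the left action, and the property of being annihilated by a given ideal of $A$. They therefore induce inverse maps of Grothendieck groups which respect supports. This proves the first sentence.

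Suppose that $\ch M\in K_Y$. Tensoring with $k_{p\nu}$ preserves $K_Y$, since it does not change the action of $U$. By \eqref{Fprop} we can choose $\nu$ such that $F(M\otimes k_{p\nu})\otimes\cT$ is globally generated and has no higher cohomology. Its global sections form an object of $\cB$ with the same support as $M$ and with class in $\cK_Y$. Lemma \ref{groth}(iii) concludes the proof.
\end{proof}

\begin{proposition}\label{verma}
For $x\in\hW$ we have $\act\kappa(M(x\cdot0))=m_x$. Consequently $\act$ maps $\cK$ isomorphically onto the span of the $m_x$.
\end{proposition}
\begin{proof}
For $\mu\in\hW\cdot0$, let $b(\mu)\in\Z[X]$ be the class of the complex of $A$-modules $R\Gamma(F(M(\mu)))$. The operator $\act\kappa(M)$ sends $e^\nu$ to the class of $R\Gamma(F(M)\otimes\cL(\nu))$. So by \eqref{Fprop}, $\act\kappa(M(\mu))$ sends $e^\nu$ to $b(\mu+p\nu)$, and $b(p\nu)=e^\nu$.

We claim that $b(s_\alpha\cdot\mu)=b(\mu)$ for each simple root $\alpha$. We may assume that $\langle\mu+\rho,\alpha^\vee\rangle>0$. Let $P$ be the minimal parabolic subgroup attached to $\alpha$, and let $M'$ be the $U$-module induced from the Weyl module of $P$ with highest weight $\mu$. Then $\ch M'=[\mu]-[s_\alpha\cdot\mu]$, and $M'$ is a $P$-equivariant $U_0$-module over $\fp^\perp$. The restriction of $M(-\rho)$ to $\fp^\perp$ is
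$$(U\otimes_{U(\fp)}{\rm St})\otimes k_{-p\rho},$$
where ${\rm St}$ is the $p$-dimensional simple $P$-module of highest weight $(p-1)\rho$. Hence, as a representation of the Frobenius quotient of $B$, the module $F(M')$ is the tensor product of $k_\rho$ with a representation of the Frobenius quotient of $P$. Since $\cL(\rho)$ has degree $-1$ on $P/B\cong\mathbb P^1$, the tensor identity gives $R\Gamma(F(M'))=0$. This proves the claim.

For $x=wt_\eta$ we now obtain
$$b(x\cdot0+p\nu)=b\big(w\cdot(p\eta+pw^{-1}\nu)\big)=e^{\eta+w^{-1}\nu}.$$
The last statement follows from Proposition \ref{kappa}, as the Verma modules give a basis of the Grothendieck group.
\end{proof}

\subsection{Reduction modulo $p$.}\label{ssred}

By Theorem \ref{bez}(iii) and Proposition \ref{verma}, $\act$ identifies the groups $\cK$ in characteristic zero and in characteristic $p$ with the same lattice of operators.

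\begin{proposition}\label{transfer}
For large $p$ there is a bijection between the $G$-orbits on $\Prim A$ in characteristic zero and in characteristic $p$, which preserves the closure order and the subgroups $\act(\cK_Y)$.
\end{proposition}
\begin{proof}
The orbits, their closures and the groups $\cK(\Gamma)$ do not change under extension of algebraically closed fields. By Lemma \ref{groth}, neither do the $\cK_Y$. So we may compare $\K=\overline{\mathbb Q}_p$ with $k=\overline\F_p$, starting from data over $\overline{\mathbb Q}$.

Choose a finite localisation $\fo$ of a ring of algebraic integers over which the following finitely many objects are defined: representatives $e$ of the nilpotent orbits, representatives of the components of the groups $G_e$, the radicals and simple modules of the algebras $A_e$ and $A^\sharp_e$, and the ideals $I_\Gamma$. After localising $\fo$ further, the following hold for every homomorphism $\fo\to k$. The elements $e$ represent the nilpotent orbits. Their centralisers are smooth over $\fo$, with constant component groups, and the orbit closures have integral fibres. The algebras $A_e$ and $A_e^\sharp$ modulo their radicals are products of matrix algebras over $\fo$. This identifies the orbits on $\Prim A$ over $\K$ and over $k$.

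We can also arrange that $I_\Gamma$ annihilates a given simple $A_e$-module over $k$ if and only if it does so over $\K$. It remains to see that the zero set of the reduction of $I_\Gamma$ is no larger than the closure of $\Gamma$. The algebra $A/I_\Gamma$ embeds in a free module over the coordinate ring of $\overline\bO$, and by generic freeness this remains true over $k$. Over $k$, the ideal of $\Gamma$ in this algebra vanishes on $\bO$, because the fibre at $e$ is semisimple with all its simple modules in $\Gamma$. So this ideal is torsion, and hence zero. The bijection therefore preserves closures.

Reduction of equivariant lattices defines a map ${\rm sp}:\cK_\K\to\cK_k$. It commutes with $\act$, since $\cT$ is defined over $\fo$ and the functors involved commute with derived base change. So ${\rm sp}$ is an isomorphism. A lattice in a module annihilated by $I_\Gamma$ is again annihilated by $I_\Gamma$, so ${\rm sp}(\cK_{Y,\K})\subseteq\cK_{Y,k}$. Such a lattice is locally free along $\bO$, by equivariance. Hence the induced map
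\begin{equation}\label{grsp}
\cK(\Gamma)_\K\longrightarrow\cK(\Gamma)_k
\end{equation}
is reduction modulo $p$ of equivariant $A_e^\sharp$-modules.

We claim that \eqref{grsp} is injective for large $p$. For a simple $A^\sharp_e$-module $E$, its stabiliser in $G_e$ acts projectively on $E$. Let $H_E$ be the resulting central extension by $\mathbb G_m$. By Clifford theory the functors $\Hom_{A_e^\sharp}(E,-)$, applied to modules which are semisimple over $A^\sharp_e$, embed $\cK(\Gamma)$ in the sum of the representation rings of the $H_E$. This is compatible with reduction. In characteristic zero, each $H_E$ has finitely many diagonalisable subgroups which together meet all semisimple conjugacy classes, namely the Cartan subgroups of a maximal reductive subgroup in the sense of \cite[\S1]{Se}. A virtual representation is determined by its restrictions to these. After enlarging $\fo$, they extend to split diagonalisable group schemes over $\fo$ mapping to $H_E$. Reduction modulo $p$ is the identity on the representation ring of such a group scheme, which proves the claim.

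Finally, suppose that ${\rm sp}(f)\in\cK_{Y,k}$ but $f\notin\cK_{Y,\K}$. Choose a minimal closed $G$-stable $Y'\supseteq Y$ with $f\in\cK_{Y',\K}$, and an orbit $\Gamma$ open in $Y'$ and not in $Y$. By Lemma \ref{groth}(i), $f$ gives a non-zero element in the kernel of \eqref{grsp}. This contradiction shows that ${\rm sp}(\cK_{Y,\K})=\cK_{Y,k}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}

By Propositions \ref{red1} and \ref{red2} it suffices to treat the principal block. Identify its Grothendieck group with $\Z\hW$ by $[x\cdot0]\mapsto x$. Let $\theta$ be the ring automorphism of $\Z\hW$ given by $x\mapsto\epsilon(x)\vartheta(x)$. Theorem \ref{char0} and Propositions \ref{kappa}, \ref{verma} and \ref{transfer} label the $G$-orbits in $\Prim U_0$ as $\Gamma_x$, with closure order $\le_L$, in such a way that
\begin{equation}\label{KY}
K_Y=\bigoplus_{\Gamma_x\subseteq Y}\Z\,\theta(C_x)
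\end{equation}
for every closed $G$-stable $Y\subseteq\Prim U_0$. In particular each $K_Y$ is a left ideal. It remains to control $\theta$.

The reflections in the walls of the alcove containing $0$ form the set $w_0Sw_0$. Let $s$ be one of them, and let $\sT$ be translation from $0$ to a weight on the $s$-wall and on no other wall. By Lemma \ref{wall}, the simple modules killed by $\sT$ form a closed set $Y_s$, and $\sT M=0$ if and only if $\Supp M\subseteq Y_s$. We claim that
$$K_{Y_s}=\{f\,|\,fs=-f\}=\Z\hW(1-s).$$
The right-hand side is the kernel of $\sT$ on characters, which gives one inclusion. For the other, since $G$ is simply connected, there is $y\in\hW$ such that $ysy^{-1}=s_\alpha$ for a simple root $\alpha$. Then $y(1-s)=y-s_\alpha y$ is, up to sign, the character of a module $M'$ as in the proof of Proposition \ref{verma}. We have $\ch\sT M'=0$, so $\sT M'=0$ and $y(1-s)\in K_{Y_s}$. As $K_{Y_s}$ is a left ideal, the claim follows.

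By \eqref{KY}, Lemma \ref{pin} applies to $\theta^{-1}(K_{Y_s})$, with $r=\vartheta^{-1}(s)$ and $\delta=-\epsilon(r)$. Thus $r\in S$ and $\epsilon(r)=1$. It follows that $\epsilon$ is trivial on $W_a$, and that $x\mapsto x'=w_0\vartheta(x)w_0$ is an automorphism of $\hW$ preserving $S$. Such an automorphism preserves the Kazhdan-Lusztig basis and $\le_L$. Therefore
$$w_0\,\theta(C_x)[0]=\pm C_{x'}[w_0\cdot0]=\pm c(x'\cdot\lambda_0).$$
Since $w_0K_Y=K_Y$, equation \eqref{KY} becomes
$$K_Y=\bigoplus_{\Gamma_x\subseteq Y}\Z\,c(x'\cdot\lambda_0).$$
We set $J(x'\cdot\lambda_0)=I_{\Gamma_x}$. Properties (i), (ii) and (iv) are now immediate. By Proposition \ref{kappa}, $\Supp M$ is the smallest $Y$ with $\ch M\in K_Y$, which is (iii). \qed

\section{The topological space.}\label{sectop}

\subsection{Degenerations of simple modules.}

We say that a simple module $L'$ \emph{occurs in a degeneration} of a simple module $L$ if there is a $U\otimes k[[t]]$-module $\mathbf L$, free of finite rank over $k[[t]]$, with the following two properties. Its generic fibre is the twist of $L\otimes k((t))$ by an element of $G(k((t)))$, and $L'$ is a composition factor of $\mathbf L/t\mathbf L$. The next result gives the relation between degenerations and cells sought in \cite[\S4.7]{Hu}. It does not compute the multiplicities.

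\begin{proposition}\label{limit}
Let $L$ and $L'$ be simple modules with $G$-primitive ideals $J_\zeta(\mu)$ and $J_\zeta(\nu)$. Then $L'$ occurs in a degeneration of $L$ if and only if $\mu\KL\nu$.
\end{proposition}
\begin{proof}
The ideal $J_\zeta(\mu)$ annihilates any $\mathbf L$ as above, so one implication follows from Theorem \ref{main}(ii).

Conversely, suppose that $L'$ is a module over $\Lambda=U/J_\zeta(\mu)$. Let $\chi$ be the $p$-character of $L$, let $\bO$ be its orbit, and let $\widehat Z$ be the completion of $Z=k[\overline\bO]$ at the $p$-character of $L'$. As $\Lambda$ embeds in a free $Z$-module, the support of $\varepsilon_{L'}(\Lambda\otimes_Z\widehat Z)$ contains an irreducible component of $\Spec\widehat Z$. So there is a local homomorphism $\widehat Z\to k[[t]]$ whose generic point lies in this support and maps to $\bO$. After a finite extension of $k((t))$, this point is $g\chi$ with $g\in G(k((t)))$.

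The image of $\varepsilon_{L'}$ in $\Lambda\otimes_Zk((t))$ is a non-zero idempotent. The simple modules of this algebra are the twists by $g$ of the $G_\chi$-conjugates of $L$, so $\varepsilon_{L'}$ acts non-trivially on one of them. Any $\Lambda\otimes_Zk[[t]]$-stable lattice $\mathbf L$ in that module satisfies $\varepsilon_{L'}(\mathbf L/t\mathbf L)\ne0$.
\end{proof}

\subsection{The closed subsets.}

Theorem \ref{main}(ii) describes the closures of the points of $\Prim U/G$. We now describe the closure of any subset.

For a set $\Pi$ of simple roots, let $G_\Pi$ be the standard Levi subgroup and let $\ft^*_\Pi$ be the space of $\xi\in\ft^*$ with $\xi(h_\alpha)=0$ for $\alpha\in\Pi$. We write $c_\Pi(\mu)$, $\KL_\Pi$ and $J^\Pi(\mu)$ for the objects attached to $G_\Pi$ and $\zeta=0$. For $\eta\in X$, let $c_\Pi(\mu;\eta)$ be obtained from $c_\Pi(\mu)$ by replacing each Verma character of highest weight $\nu$ by $[\nu+\eta]$.

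Given $\xi\in\ft_\Pi^*$, write $\xi=\zeta+d\eta$ with $\zeta$ adapted, and set
\begin{equation}\label{family}
Y_{\Pi,\mu}(\xi)=\bigcup_\nu V(J_\zeta(\nu)).
\end{equation}
Here $\nu$ runs over the weights such that the basis element $c(\nu)$ for $\zeta$ occurs in $c_\Pi(\mu';\eta)$ for some $\mu'$ with $\mu\KL_\Pi\mu'$. The family $Y_{\Pi,\mu}$ depends only on $\Pi$ and the ideal $J^\Pi(\mu)$. There are finitely many such families, because $G_\Pi$ has finitely many orbits on simple modules with nilpotent $p$-character.

\begin{theorem}\label{top}
The set $Y_{\Pi,\mu}(\xi)$ does not depend on the decomposition of $\xi$. Every orbit closure in $\Prim U$ is of this form. For any subset $\Sigma\subseteq\ft^*_\Pi$, with Zariski closure $\overline\Sigma$, we have
$$\overline{\bigcup_{\xi\in\Sigma}Y_{\Pi,\mu}(\xi)}\ =\ \bigcup_{\xi\in\overline\Sigma}Y_{\Pi,\mu}(\xi).$$
Consequently the closed $G$-stable subsets of $\Prim U$ are precisely the finite unions of sets as on the right-hand side.
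\end{theorem}
\begin{proof}
Let $\fp\supseteq\fb$ be the parabolic subalgebra attached to $\Pi$. For $N$ in the category $\cO$ of $\fg_\Pi$, put $N_\xi=U\otimes_{U(\fp)}(N\otimes k_\xi)$. By looking at fibres over the $p$-centre, we see that the simple subquotients of $N_\xi$ are those of the modules induced from $E\otimes k_\xi$, with $E$ a simple subquotient of $N$. So $\Supp N_\xi$ depends only on $\Supp N$ and $\xi$, and is monotone in $\Supp N$.

Letting $B$ act on $k_\xi$ through $\eta$ makes $N_\xi$ an object of $\cO_\zeta$. By Theorem \ref{main}(iv) for $G_\Pi$, the characters of the $N_\xi$ with $J^\Pi(\mu)N=0$ have the same span as the $c_\Pi(\mu';\eta)$ with $\mu\KL_\Pi\mu'$. Now fix $N$ with $(\ann N)^\flat=J^\Pi(\mu)$, using Corollary \ref{duflo}. Monotonicity and Theorem \ref{main}(iii) for $G$ give
$$\Supp N_\xi=Y_{\Pi,\mu}(\xi).$$
This proves the first claim. Every central character comes from an adapted $\zeta$ for which $R_\zeta$ is generated by a set $\Pi$ of simple roots. In that case \eqref{family} reads $Y_{\Pi,\mu}(\zeta)=V(J_\zeta(\mu))$, which proves the second claim.

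Finally, consider $N_\Sigma=U\otimes_{U(\fp)}(N\otimes k[\overline\Sigma])$. This is a finitely generated $U$-module with $B$-stable annihilator. It is free over $k[\overline\Sigma]$ with fibres $N_\xi$, so $\ann N_\Sigma=\bigcap_{\xi\in\Sigma}\ann N_\xi$. Hence the left-hand side of the formula in the theorem is $\Supp N_\Sigma$. A fibre of $N_\Sigma$ over the $p$-centre is finite dimensional, so is filtered by quotients of modules $N_\xi$ with $\xi\in\overline\Sigma$. The simple subquotients of $N_\Sigma$ are therefore exactly those of these $N_\xi$. By Lemma \ref{sat}, $\Supp N_\Sigma$ also equals the right-hand side. The last statement follows since there are finitely many families.
\end{proof}

\section{Applications and an example.}\label{secapp}

\subsection{Comparison with characteristic zero.}

Let $G$ be semisimple. For $\mu\in X$, let $L_{\mathbb C}(\mu)$ be the simple highest weight module of the complex Lie algebra of the same type, and let $I(\mu)$ be its annihilator. The highest weight vector generates a lattice over the enveloping algebra of the Chevalley $\Z$-form. Its reduction $L_k(\mu)$ is an object of $\cO$.

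\begin{corollary}
If $|\langle\mu+\rho,\alpha^\vee\rangle|<p$ for all roots $\alpha$, then the radical of $(\ann L_k(\mu))^\flat$ is $J(\mu)$. For two such weights in one dot orbit of $W$, we have
$$I(\mu)\subseteq I(\nu)\quad\Leftrightarrow\quad J(\mu)\subseteq J(\nu).$$
\end{corollary}
\begin{proof}
The weight $\mu$ has a reduced expression $w\cdot\lambda$ with $w\in W$. The Kazhdan-Lusztig character formula gives $\ch L_k(\mu)=c(\mu)$, so the first claim is Theorem \ref{main}(iii). The left order of $W_a$ restricts to that of its parabolic subgroup $W$. The second claim thus follows from Theorem \ref{main}(ii) and the theorem of Joseph and Vogan, in the form of Theorem 5.1 of \cite{CM}.
\end{proof}

\subsection{The ideals for $\mathfrak{gl}(m|n)$.}

Let $G=GL(m)\times GL(n)$ with $m,n\geq1$, and write $\mathfrak s=\mathfrak{gl}(m|n)=\mathfrak s_{-1}\oplus\fg\oplus\mathfrak s_1$. Let $h\in\fg$ be the identity matrix of $\mathfrak{gl}(m)$, and assume also that $p>mn+1$. Combining Theorem \ref{main} with the argument behind Letzter's bijection \cite{Le} gives a modular analogue of Theorem 2.1(i) and (ii) in \cite{CM}.

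\begin{corollary}
There is a bijection $J_\zeta(\mu)\mapsto J^{\mathfrak s}_\zeta(\mu)$ from the $G$-primitive ideals of $U(\fg)$ to those of $U(\mathfrak s)$. If $d\mu(h)=d\nu(h)$, in particular if $\nu\in\hW\cdot\mu$, then
$$J^{\mathfrak s}_\zeta(\mu)\subseteq J^{\mathfrak s}_\zeta(\nu)\quad\Leftrightarrow\quad\mu\KL\nu.$$
\end{corollary}
\begin{proof}
Let $E$ be a simple $\fg$-module on which $h$ acts by $a$. On the Kac module $\bigwedge(\mathfrak s_{-1})\otimes E$, the element $h$ has the distinct eigenvalues $a,a-1,\dots,a-mn$. So this module has a unique simple quotient $L(E)$. Every simple $\mathfrak s$-module arises in this way, up to parity, since it has non-zero $\mathfrak s_1$-invariants.

Let ${\rm pr}:U(\mathfrak s)\to U(\fg)$ be the projection along $\mathfrak s_{-1}U(\mathfrak s)+U(\mathfrak s)\mathfrak s_1$. An element $u$ annihilates $L(E)$ if and only if ${\rm pr}(U(\mathfrak s)uU(\mathfrak s))$ annihilates $E$. As ${\rm pr}$ is equivariant, $(\ann E)^\flat\mapsto(\ann L(E))^\flat$ is well defined, surjective and order preserving.

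If $u\in(\ann E)^\flat$, then $u\prod_{i=1}^{mn}(h-a+i)$ lies in $(\ann L(E))^\flat$. So the map also reflects inclusions between ideals with the same value of $a$. Finally, the eigenvalues of $h$ on $L(E)$ form a string $a,a-1,\dots$ of length less than $p$. Hence $a$ is determined by $(\ann L(E))^\flat$, and the map is injective.
\end{proof}

We have not determined the inclusions for $\mathfrak{gl}(m|n)$ between ideals with different values of $h$.

\subsection{The inclusions for $\mathfrak{sl}(3)$.}

Let $\lambda\in\mathsf C$, and let $a_0,a_1,a_2$ be the values at $\lambda$ of the three affine coroots which are positive on $\mathsf C$ and vanish on its walls. Then $a_0+a_1+a_2=p$. There are ten orbits of simple modules with this central character, see \cite{Ja1}. The regular nilpotent orbit carries one module $L$, and the subregular orbit carries three modules $L_i$ of dimension $a_ip^2$. For $\{i,j,l\}=\{0,1,2\}$, the six restricted modules have dimensions
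$$\dim L_{ij}=\tfrac12a_ia_j(a_i+a_j),\qquad\dim L_i'=\tfrac12(a_i+a_j)(a_i+a_l)(a_i+p)-\dim L_{jl}.$$
In each case the indices are the walls for which translation kills the module, so they give the right descent set of the corresponding left cell. Since $x\le_Ls_i$ if and only if $xs_i<x$, Theorem \ref{main} yields the following Hasse diagram, with the larger ideals at the top.
\begin{displaymath}
\xymatrix{
L_{02}&L_0'&L_{01}&L_1'&L_{12}&L_2'\\
&L_0\ar@{-}[ul]\ar@{-}[u]\ar@{-}[ur]&&L_1\ar@{-}[ul]\ar@{-}[u]\ar@{-}[ur]&&L_2\ar@{-}[ul]\ar@{-}[u]\ar@{-}[ulllll]\\
&&&L\ar@{-}[ull]\ar@{-}[u]\ar@{-}[urr]&&
}
\end{displaymath}
By Proposition \ref{limit}, the restricted modules which occur in degenerations of $L_i$ are $L_i'$, $L_{ij}$ and $L_{il}$. This agrees with the polynomial identity
$$a_ip^2=\dim L_i'+\dim L_{ij}+\dim L_{il}.$$

\end{document}
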